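\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\im}{{\rm i}}
\newcommand{\hKS}{h_{\rm KS}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Optimal Entropy Bound for Semiclassical Measures\\ of Quantum Cat Maps in Arbitrary Dimension}
\author{Claude}
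\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the entropy conjecture of Anantharaman and Nonnenmacher for all linear symplectic maps of the torus $\T^{2d}$: every semiclassical measure carries at least half of the topological entropy, whatever the Lyapunov exponents are. We also show that every hyperbolic map of $\T^2$ has a semiclassical measure with no Lebesgue component.
\end{abstract}

\section{Introduction and statement}

This paper studies the limit $N\to\infty$ in the eigenvalue problem
\begin{equation}\label{eig}
M_N\psi_N=e^{\im\alpha_N}\psi_N\ ,\qquad \psi_N\in\cH_N\simeq\mathbb C^{N^d}\ ,
\end{equation}
where the unitary operator $M_N$ quantizes, with Planck constant $1/N$, the map
\[
z\mapsto Az\ ,\qquad z\in\T^{2d}=\R^{2d}/\Z^{2d}\ ,\quad A\in{\rm Sp}(2d,\Z)\ .
\]
The weak limits of the phase space distributions of the $\psi_N$ are $A$-invariant probability measures, called semiclassical measures. The Kolmogorov--Sinai entropy $\hKS(\mu)$ tells how far such a measure is from being localized. It vanishes on periodic orbits, and Lebesgue measure attains its largest value, the topological entropy
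\[
\Lambda:=\lambda_1+\dots+\lambda_d\ .
\]
Here $\lambda_1\geq\dots\geq\lambda_d\geq0$, and $e^{\pm\lambda_i}$ are the moduli of the eigenvalues of $A$.

Anantharaman and Nonnenmacher \cite{AN1,AN2} conjectured that the entropy of a semiclassical measure of a quantized Anosov system is at least half of the mean logarithm of the unstable Jacobian. For \eqref{eig} this reads
\begin{equation}\label{conj}
\hKS(\mu)\geq\tfrac12\Lambda\ .
\end{equation}
We prove \eqref{conj} for every $A\in{\rm Sp}(2d,\Z)$. The matrix need not be hyperbolic, diagonalizable or irreducible.

We start from the principle on which Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR} based their reducibility theorem. Affine symplectic maps are quantized with no remainder, so a classical construction made only of such maps passes to the quantum system on any time scale. In \cite{BGMR} the construction is a KAM iteration. Here it is a code. We write a message into a translation by a point of the grid $N^{-1}\Z^{2d}$, in such a way that $A$ displays its letters one after the other. The grid holds $2d\log N$ units of information, while at most $d\log N$ can be read from a state of $\cH_N$. When the translation is applied to an eigenstate, half of the message must therefore be hidden by noise, and the rate of this noise is at most $\hKS(\mu)$.

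The difficulty in \eqref{conj} comes from unequal exponents. Symbolic calculus stops at the Ehrenfest time $\lambda_1^{-1}\log N$, which is set by the fastest direction, and by then the slow directions have not reached the Planck scale. If the characteristic polynomial of $A$ is irreducible, our code runs for a time close to $2d\Lambda^{-1}\log N$, which depends only on the mean exponent. The exact correspondence is what allows us to use these longer times. In the appendix it serves a second purpose, the construction of semiclassical measures which are singular with respect to Lebesgue measure.

\vskip10pt

We now review earlier work. Quantum cat maps were introduced in \cite{HB}, and quantum ergodicity was proved for them in \cite{BD}. All eigenstates equidistribute along a set of $N$ of density one, for hyperbolic $A$ when $d=1$ \cite{KR} and under algebraic conditions on $A$ when $d\geq2$ \cite{KORS}. On the other hand, for $d=1$ Faure, Nonnenmacher and De Bi\`evre \cite{FND} found semiclassical measures with half of their mass on a periodic orbit. For $d\geq2$ Kelmer \cite{Ke} found semiclassical measures carried by subtori.

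Entropy bounds go back to Anantharaman \cite{An}. They were improved in \cite{AN2,AKN} by means of an entropic uncertainty principle, which gives the conjectured constant on manifolds of constant negative curvature. Rivi\`ere \cite{Ri1} obtained this constant for Anosov surfaces. For cat maps with $d=1$, Faure and Nonnenmacher \cite{FN} showed that the atomic part of $\mu$ weighs no more than its Lebesgue part, and Brooks \cite{Br} proved a refined form of \eqref{conj}. For general $d$ the best bound known to us is that of Rivi\`ere \cite{Ri2},
\begin{equation}\label{riv}
\hKS(\mu)\geq\sum_{i=1}^d\max\Big(\lambda_i-\frac{\lambda_1}{2},\,0\Big)\ .
\end{equation}
It reaches $\Lambda/2$ only when all the positive exponents coincide. Finally, fractal uncertainty principles give strong information on the support of $\mu$ \cite{DJ,Ki}, which does not imply \eqref{conj}.

\vskip10pt

To state the result we recall the quantization of the torus (see \cite{BD,Ri2,DJ}). Let $J$ be the standard symplectic matrix and $\omega(k,l):=k\cdot Jl$. The space $\cH_N$ has dimension $N^d$. It carries an irreducible family of unitary operators $W(k)$, $k\in\Z^{2d}$, such that
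\begin{equation}\label{weyl}
W(k)W(l)=e^{\im\pi\omega(k,l)/N}W(k+l)\ .
\end{equation}
The Weyl and anti-Wick quantizations of $a(z)=\sum_k\hat a(k)e^{2\pi\im k\cdot z}$ are
\[
\Op(a):=\sum_k\hat a(k)W(k)\ ,\qquad \Op^+(a):=\sum_k\hat a(k)e^{-\pi|k|^2/2N}W(k)\ .
\]
The second one is defined for bounded Borel $a$ and is nonnegative if $a\geq0$. For smooth $a$ the two differ by $O(1/N)$ in norm. For every $A$ and $N$ one can choose the family $W(k)$ and a unitary operator $M_N$ so that
\begin{equation}\label{egorov}
M_N^{-1}\Op(a)M_N=\Op(a\circ A)\ ,\qquad\forall a\in C^\infty(\T^{2d})\ .
\end{equation}
We fix any such choice.

\begin{definition}
A \emph{state} is an operator $\rho\geq0$ on $\cH_N$ with trace one. Its von Neumann entropy is $S(\rho):=-\Tr\rho\log\rho\in[0,d\log N]$. Its \emph{Husimi measure} $\mu_\rho$ is the probability measure defined by $\int a\,d\mu_\rho=\Tr(\rho\Op^+(a))$. A unit vector is identified with the orthogonal projector onto it. A \emph{semiclassical measure} is a weak limit, along a sequence $N\to\infty$, of the Husimi measures of normalized solutions of \eqref{eig}.
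\end{definition}

We call \emph{slope} of a monic polynomial $p$ the number
\[
\sigma(p):=\frac1{\deg p}\sum_{p(\zeta)=0}\log\max(1,|\zeta|)\ .
\]
Let $\sigma_*\geq0$ be the smallest slope of an irreducible factor, over $\Q$, of the characteristic polynomial of $A$. Our main result is the following.

\begin{theorem}\label{main}
Let $A\in{\rm Sp}(2d,\Z)$. Every semiclassical measure $\mu$ satisfies $\hKS(\mu)\geq\Lambda/2$.

More generally, along a sequence $N\to\infty$, let $\rho_N$ be states such that $\mu_{\rho_N}\rightharpoonup\mu$ and, in trace norm,
\begin{equation}\label{inv}
\|M_N\rho_NM_N^{-1}-\rho_N\|_1=o(1/\log N)\ .
\end{equation}
Then $\mu$ is $A$-invariant and
\begin{equation}\label{bound}
\hKS(\mu)\geq\frac\Lambda2+\sigma_*\limsup_{N\to\infty}\frac{S(\rho_N)}{\log N}\ .
\end{equation}
\end{theorem}

\begin{remark}
The constant $1/2$ is optimal, also when the exponents are unequal. Following \cite{Ke}, take $A={\rm diag}(B,{}^tB^{-1})$ with $B\in{\rm GL}(d,\Z)$. It is quantized on $\ell^2(\Z^d/N\Z^d)$ by $\psi\mapsto\psi\circ B^{-1}$. The eigenvectors $\delta_0$ give the Haar measure of $\{0\}\times\T^d$, whose entropy is $\Lambda/2$. For instance, if $B$ has characteristic polynomial $x^3-x-1$, the exponents are $\lambda_1,\lambda_1/2,\lambda_1/2$, and \eqref{riv} gives only $\Lambda/4$.
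\end{remark}

\begin{remark}
Assumption \eqref{inv} covers quasimodes with error $o(1/\log N)$. The linearity of the map is essential to our proof, and we make no claim on the conjecture for nonlinear Anosov systems.
\end{remark}

A first consequence is that the bound $1/2$ of \cite{FN} on the weight of scars holds in every dimension.

\begin{corollary}
Let $\Lambda>0$ and let $\mu=\beta\mu_0+(1-\beta)\mu_1$ be a semiclassical measure, where $\beta\in[0,1]$, $\mu_0,\mu_1$ are invariant probability measures and $\hKS(\mu_0)=0$. Then $\beta\leq1/2$. In particular the periodic orbits carry at most half of the mass of $\mu$.
\end{corollary}

\begin{proof}
Entropy is affine, hence $\Lambda/2\leq(1-\beta)\hKS(\mu_1)\leq(1-\beta)\Lambda$.
\end{proof}

The last term of \eqref{bound} limits the number of eigenstates with a given atypical behaviour. Estimates of this kind on manifolds were obtained in \cite{AR}.

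\begin{corollary}\label{count}
Assume that $\Lambda>0$ and that the characteristic polynomial of $A$ is irreducible over $\Q$. Given $a\in C^\infty(\T^{2d};\R)$ and $b\in\R$, let $h$ be the supremum of $\hKS(\nu)$ over the invariant probability measures with $\int a\,d\nu\geq b$. Then an orthonormal family of eigenvectors of $M_N$ with $\langle\Op(a)\psi,\psi\rangle\geq b$ has at most $N^{d(2h/\Lambda-1)+o(1)}$ elements.
\end{corollary}

The measures of \cite{FND} satisfy \eqref{conj} because half of their mass is Lebesgue. One could suspect that this is always the reason when $d=1$, since there are then no invariant subtori of dimension one. The next theorem, proved in Appendix \ref{app}, shows that it is not. To our knowledge it gives the first examples of this kind on $\T^2$.

\begin{theorem}\label{sing}
Every hyperbolic $A\in{\rm SL}(2,\Z)$ has a semiclassical measure which is singular with respect to Lebesgue measure.
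\end{theorem}

\section{Proof}

Let $G_N:=N^{-1}\Z^{2d}/\Z^{2d}\subset\T^{2d}$ be the grid. The next two remarks express the exact correspondence, first for translations and then for linear maps.

\begin{remark}\label{key1}
For $v\in N^{-1}\Z^{2d}$ put $l=NJ^{-1}v$. By \eqref{weyl},
\begin{equation}\label{transl}
W(l)^{-1}\Op(a)W(l)=\Op(a(\cdot+v))\ ,
\end{equation}
and the same holds for $\Op^+$. If $v\in\Z^{2d}$, then $W(l)$ is a scalar by irreducibility. Thus $\tau_v\rho:=W(l)\rho W(l)^{-1}$ defines an action of $G_N$ on states. It preserves $S$, and $\mu_{\tau_v\rho}$ is the translate of $\mu_\rho$ by $v$.
\end{remark}

\begin{remark}\label{key2}
Write $\rho(t):=M_N^t\rho M_N^{-t}$. The operators $\Op(a)$ span all operators on $\cH_N$, so \eqref{egorov} and \eqref{transl} give
\[
(\tau_v\rho)(t)=\tau_{A^tv}\big(\rho(t)\big)\ ,\qquad\forall t\in\Z\ .
\]
Hence, if $X$ is a random element of $G_N$, the Husimi measure of $(\mathbb E\,\tau_X\rho)(t)$ is the law of $Z+A^tX$, where $Z$ is independent of $X$ and has law $\mu_{\rho(t)}$. There is no restriction on $t$.
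\end{remark}

We denote by $H$ the Shannon entropy. Besides the concavity of $S$ we use one result of quantum information theory (see also \cite[Theorem 12.1]{NC}).

\begin{theorem}[Holevo \cite{Ho}]
Let $U$ be a random variable taking finitely many values $u$ with probabilities $p_u$, and let $\rho_u$ be states. Let $E_y\geq0$ be finitely many operators whose sum is the identity, and let $Y$ satisfy $\mathbb P(Y=y\,|\,U=u)=\Tr(\rho_uE_y)$. Then
\begin{equation}\label{holevo}
H(U)-H(U|Y)\leq S\Big(\sum_up_u\rho_u\Big)-\sum_up_uS(\rho_u)\ .
\end{equation}
\end{theorem}

\begin{remark}\label{cont}
Inequality \eqref{holevo} remains true if $Y\in\T^{2d}$ has conditional law $\mu_{\rho_u}$ given $U=u$. To see this, take for $E_y$ the anti-Wick quantizations of the indicator functions of the dyadic cubes of side $2^{-n}$, and let $n\to\infty$ using martingale convergence.
\end{remark}

Next we split $A$ into irreducible pieces, ordered by increasing slope.

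\begin{lemma}\label{filt}
There are rational $A$-invariant subspaces $\{0\}=V_0\subset V_1\subset\dots\subset V_r=\R^{2d}$ such that:
\begin{itemize}
\item[(i)] the characteristic polynomial $p_j$ of $A$ on $V_j/V_{j-1}$ is irreducible over $\Q$;
\item[(ii)] the slopes $\sigma_j:=\sigma(p_j)$ satisfy $\sigma_*=\sigma_1\leq\dots\leq\sigma_r$;
\item[(iii)] if $\sigma_j<\sigma_{j+1}$, then $\omega$ is nondegenerate on $V_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $\Q^{2d}$ is the direct sum of the spaces $\ker p(A)^{2d}$, where $p$ runs over the distinct irreducible factors of the characteristic polynomial. Order them by increasing slope and take a maximal chain of invariant subspaces in each. This gives (i) and (ii).

If $\sigma_j<\sigma_{j+1}$, then $V_j\otimes\mathbb C$ is the sum of the generalized eigenspaces of all the eigenvalues whose minimal polynomial has slope at most $\sigma_j$. Every factor has constant term $\pm1$, so the minimal polynomials of $\zeta$ and $1/\zeta$ have the same slope. Our set of eigenvalues is therefore stable under inversion. The generalized eigenspaces of $\zeta$ and $\zeta'$ are $\omega$-orthogonal unless $\zeta\zeta'=1$. Hence $V_j$ has an $\omega$-orthogonal complement, which proves (iii).
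\end{proof}

Put $\Lambda_j:=\sigma_j\deg p_j$, so that $\sum_j\Lambda_j=\Lambda$, and $\Gamma_j:=V_j\cap\Z^{2d}$. Let $\T_j\subset\T^{2d}$ be the subtorus defined by $V_j$, and let $G_{N,j}\subset\T_j\cap G_N$ be the image of $N^{-1}\Gamma_j$. The classical input is the following theorem, which is proved in Section \ref{classical}.

\begin{theorem}\label{code}
Let $\sigma_j>0$. There exist $\epsilon,c>0$ such that the following holds for every integer $L\geq1$ and every $\eta\in(0,1)$. For $N$ large enough, set
\[
K:=\Big\lfloor\frac{(1-\eta)\log N}{\sigma_jL}\Big\rfloor\ .
\]
Then there are a finite set $\cC$ and maps $v_0,\dots,v_{K-1}:\cC\to G_{N,j}$ such that:
\begin{itemize}
\item[(i)] $\#\cC\geq ce^{L\Lambda_j}$;
\item[(ii)] for $u=(u_0,\dots,u_{K-1})\in\cC^K$ put $x_i(u):=\sum_{l=i}^{K-1}v_l(u_l)$. If $u,u'\in\cC^K$ and $u_i\neq u_i'$, then
\[
\max_{0\leq t\leq L}\dist\Big(A^{iL+t}\big(x_i(u)-x_i(u')\big),\,\T_{j-1}\Big)>\epsilon\ .
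\]
\end{itemize}
\end{theorem}

From now on $\rho=\rho_N$ and $\mu$ are as in Theorem \ref{main}. The invariance of $\mu$ follows from \eqref{egorov} and \eqref{inv}. Let $h^{(j)}$ be the entropy of the projection of $\mu$ to $\T^{2d}/\T_j$, and put $h_j:=h^{(j-1)}-h^{(j)}\geq0$. Then $\sum_jh_j=\hKS(\mu)$. On the quantum side we define
\[
\rho^{(j)}:=\frac1{\#G_{N,j}}\sum_{v\in G_{N,j}}\tau_v\rho\ ,\qquad S_j:=S(\rho^{(j)})\ .
\]
The code allows us to compare these two sequences of entropies.

\begin{proposition}\label{incr}
For $j=1,\dots,r$ one has
\[
\liminf_{N\to\infty}\ \sigma_j\,\frac{S_j-S_{j-1}}{\log N}\geq\Lambda_j-h_j\ .
\]
\end{proposition}

\begin{proof}
If $\sigma_j=0$, then $\Lambda_j=0$ and there is nothing to prove. Otherwise fix $L,\eta$ and apply Theorem \ref{code}.

Choose a finite partition $\cP$ of $\T^{2d}/\T_{j-1}$ into sets of diameter at most $\epsilon$. Choose a finite partition $\cQ$ of $\T^{2d}/\T_j$ whose entropy rate satisfies $h_\mu(A,\cQ)\geq h^{(j)}-\eta$. Any partition of small enough diameter will do \cite[Theorem 8.3]{Wa}. We pull both partitions back to $\T^{2d}$. We take them independent of $L$ and with $\mu$-negligible boundaries. Write $\cP^L:=\bigvee_{t=0}^LA^{-t}\cP$, denote by $\cP^L(z)$ the atom containing $z$, and do the same for $\cQ$.

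\emph{Encoding.} Let $U$ be uniform on $\cC^K$, and let $X$ be uniform on $G_{N,j-1}$ and independent of $U$. With $x_K:=0$, define the states
\[
\gamma_i:=\mathbb E\,\tau_{x_i(U)+X}\,\rho\ ,\qquad i=0,\dots,K\ .
\]
Then $\gamma_K=\rho^{(j-1)}$. The average of $\tau_v\gamma_0$ over $v\in G_{N,j}$ is $\rho^{(j)}$, so $S_j\geq S(\gamma_0)$ by concavity. Thus
\begin{equation}\label{tele}
S_j-S_{j-1}\geq\sum_{i=0}^{K-1}\big(S(\gamma_i)-S(\gamma_{i+1})\big)\ .
\end{equation}

\emph{Measurement.} Fix $i$. The states $(\tau_{v_i(w)}\gamma_{i+1})(iL)$, $w\in\cC$, all have entropy $S(\gamma_{i+1})$, and their average is $\gamma_i(iL)$. By Remarks \ref{key2} and \ref{cont},
\begin{equation}\label{step}
S(\gamma_i)-S(\gamma_{i+1})\geq\log\#\cC-H(U_i|Y)\ ,\qquad Y:=Z+A^{iL}\big(x_i(U)+X\big)\ ,
\end{equation}
where $Z$ has law $\mu_{\rho(iL)}$ and is independent of $(U,X)$.

\emph{Decoding.} The letter $U_i$ is determined by the pair $(Y,\cP^L(Z))$. Indeed, suppose that two values $(z,u,x)$ and $(z',u',x')$ of $(Z,U,X)$ give the same pair. For $0\leq t\leq L$ we have
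\[
A^{iL+t}\big(x_i(u)-x_i(u')\big)=A^tz'-A^tz\quad\text{modulo }\T_{j-1}\ .
\]
The right hand side is within $\epsilon$ of $\T_{j-1}$, so $u_i=u_i'$ by Theorem \ref{code}(ii). Moreover $Y-Z\in\T_j$, so $\cQ^L(Z)$ is a function of $Y$. It follows that
\begin{equation}\label{dec}
H(U_i|Y)\leq H\big(\cP^L(Z)\,|\,Y\big)\leq H\big(\cP^L(Z)\,|\,\cQ^L(Z)\big)\ .
\end{equation}

Since $iL=O(\log N)$, assumption \eqref{inv} shows that $\mu_{\rho(iL)}-\mu_\rho\to0$ in total variation, uniformly in $i$. The atoms of $\cP^L\vee\cQ^L$ have $\mu$-negligible boundaries. Hence the right hand side of \eqref{dec} tends to $H_\mu(\cP^L|\cQ^L)$, uniformly in $i$. Combining \eqref{tele}--\eqref{dec} with the value of $K$, we get
\[
\liminf_{N\to\infty}\ \sigma_j\,\frac{S_j-S_{j-1}}{\log N}\geq(1-\eta)\Big(\Lambda_j+\frac{\log c}{L}-\frac1LH_\mu(\cP^L|\cQ^L)\Big)\ .
\]
The partition $\cP\vee\cQ$ is pulled back from $\T^{2d}/\T_{j-1}$, so
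\[
\lim_{L\to\infty}\frac1LH_\mu(\cP^L|\cQ^L)=h_\mu(A,\cP\vee\cQ)-h_\mu(A,\cQ)\leq h_j+\eta\ .
\]
We conclude by letting $L\to\infty$ and then $\eta\to0$.
\end{proof}

If $r=1$, this proposition and the bound $S_1\leq d\log N$ already give \eqref{bound}. When there are several slopes we also need the following form of the uncertainty principle.

\begin{lemma}\label{unc}
If $\omega$ is nondegenerate on $V_j$, then $S_j\geq\frac12\dim V_j\,\log N-C$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
Let $\dim V_j=2m$. The space $J^{-1}V_j$ is rational and symplectic. So there are an integer $D\geq1$ and vectors $e_1,f_1,\dots,e_m,f_m\in J^{-1}\Gamma_j$ with $\omega(e_a,f_b)=D\delta_{ab}$ and $\omega(e_a,e_b)=\omega(f_a,f_b)=0$. By construction $\rho^{(j)}$ commutes with $W(l)$ for all $l\in J^{-1}\Gamma_j$.

Each eigenspace of $\rho^{(j)}$ thus contains a joint eigenvector $\varphi$ of the commuting operators $W(e_a)$. It also contains the vectors $W(\sum_an_af_a)\varphi$, for all integers $0\leq n_a<N/D$. On such a vector the eigenvalue of $W(e_a)$ is multiplied by $e^{2\pi\im n_aD/N}$, so these vectors are mutually orthogonal. Every eigenvalue of $\rho^{(j)}$ therefore has multiplicity at least $(N/D)^m$, and so is at most $(D/N)^m$. This gives $S_j\geq m\log(N/D)$.
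\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $R_j:=S_j-\frac12\dim V_j\,\log N$. Then $R_0=S(\rho)$ and $R_r\leq0$. By Lemmas \ref{filt} and \ref{unc}, $R_j\geq-C$ whenever $\sigma_j<\sigma_{j+1}$. Summation by parts gives
\begin{align*}
\sum_{j=1}^r\sigma_j(S_j-S_{j-1})
&=\frac\Lambda2\log N+\sigma_rR_r-\sum_{j=1}^{r-1}(\sigma_{j+1}-\sigma_j)R_j-\sigma_1R_0\\
&\leq\frac\Lambda2\log N-\sigma_*S(\rho)+C'\ .
\end{align*}
By Proposition \ref{incr} the left hand side is at least $(\Lambda-\hKS(\mu)-o(1))\log N$. This proves \eqref{bound}. Eigenvectors satisfy \eqref{inv} trivially, so \eqref{conj} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Consider a sequence of such families, with $n_N\geq1$ elements. Let $\rho_N$ be the projector onto their span divided by $n_N$. It commutes with $M_N$, and $S(\rho_N)=\log n_N$. Pass to a subsequence along which $\log n_N/\log N$ tends to its upper limit $s$ and $\mu_{\rho_N}\rightharpoonup\mu$. Then $\int a\,d\mu\geq b$. Since $\sigma_*=\Lambda/2d$, estimate \eqref{bound} gives $h\geq\Lambda/2+s\Lambda/2d$, which is the claim.
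\end{proof}

\section{A classical coding result}\label{classical}

This section contains the proof of Theorem \ref{code}. We work in $V:=V_j/V_{j-1}$ with the quotient Euclidean norm $|\cdot|$, and we still denote by $A$ the induced map. The image $\Gamma$ of $\Gamma_j$ is an $A$-invariant lattice in $V$. For $w\in V$ let $[w]$ be the distance to $\T_{j-1}$ of the image in $\T^{2d}$ of any representative of $w$. This function satisfies the triangle inequality, and there is $r_0>0$ such that
\begin{equation}\label{inj}
[w]\leq|w|\ ,\qquad\text{with equality if }|w|\leq r_0\ .
\end{equation}

\subsection{General strategy}

The letters will be small vectors of the unstable space of $A$. If we could use arbitrary translations, we would encode the letter $w$ in position $i$ by $A^{-iL}w$. This vector stays exponentially small before time $iL$, and during the next $L$ steps it separates from the other letters.

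However, only points of the grid act on $\cH_N$. Rounding to the nearest one makes an error which may be of order one already at the Ehrenfest time. Irreducibility provides a better rounding, whose error grows only at the rate $\sigma_j$.

\subsection{Shadowing by orbits of the grid}

\begin{lemma}\label{shadow}
There exists $C>0$ such that for all integers $N,T\geq1$ and all $w\in V$ there is $v\in N^{-1}\Gamma$ with
\[
\max_{0\leq t\leq T}|A^t(w-v)|\leq\frac{Ce^{\sigma_jT}}{N}\ .
\]
\end{lemma}

\begin{proof}
Let $n=\dim V$. The polynomial $p_j$ has simple roots. So $V$ is a direct sum of invariant lines and planes $E_\alpha$, on each of which $A$ is a similarity of ratio $r_\alpha$ for a suitable Euclidean norm $|\cdot|_\alpha$. Define
\[
\|w\|_T:=\max_\alpha\ \max(1,r_\alpha)^T\,|w_\alpha|_\alpha\ .
\]
With constants independent of $T$, we have $\|Aw\|_T\leq C\|w\|_T$ and $|A^tw|\leq C\|w\|_T$ for $0\leq t\leq T$.

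The volume of the unit ball of $\|\cdot\|_T$ is a fixed multiple of $e^{-\Lambda_jT}=e^{-n\sigma_jT}$. By Minkowski's convex body theorem there is $g\in\Gamma\setminus\{0\}$ with $\|g\|_T\leq Ce^{\sigma_jT}$. The lattice vectors $g,Ag,\dots,A^{n-1}g$ obey the same bound with a larger constant. They form a basis of $V$, because $p_j$ is irreducible and so $V$ has no nontrivial rational invariant subspace.

Expand $Nw$ in this basis and replace each coefficient by its integer part. We obtain a point $Nv\in\Gamma$ with $\|Nw-Nv\|_T\leq Ce^{\sigma_jT}$.
\end{proof}

\subsection{The alphabet}

Let $V^+$ be the sum of the $E_\alpha$ with $r_\alpha>1$. Then $|\det A|_{V^+}|=e^{\Lambda_j}$, and $\|A\|>1$ since $\sigma_j>0$. Define $\epsilon$ and $\delta$, independently of $L$ and $\eta$, by
\begin{equation}\label{param}
2\|A\|\,\epsilon=r_0\ ,\qquad\delta\sum_{t\geq0}\big\|A^{-t}|_{V^+}\big\|=\frac\epsilon4\ .
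\end{equation}

\begin{lemma}\label{alphabet}
There exists $c>0$ such that for every $L\geq1$ the ball $\{w\in V^+:|w|\leq\delta\}$ contains a finite set $\cC$ with $\#\cC\geq ce^{L\Lambda_j}$ and
\[
\max_{0\leq t\leq L}\,[A^t(w-w')]\geq2\epsilon\qquad\text{for all distinct }w,w'\in\cC\ .
\]
\end{lemma}

\begin{proof}
Take a maximal subset $\cC$ of the ball such that $|A^L(w-w')|\geq2\epsilon$ for distinct $w,w'$. The balls of radius $2\epsilon$ centred on $A^L\cC$ cover the image of the ball under $A^L$. Comparing volumes in $V^+$ gives the bound on $\#\cC$.

Given distinct $w,w'\in\cC$, let $t\in[0,L]$ be the first time at which $|A^t(w-w')|\geq2\epsilon$. Since $|w-w'|\leq2\delta\leq\epsilon/2$, we have $t\geq1$, and hence $|A^t(w-w')|\leq2\|A\|\epsilon=r_0$. Now apply \eqref{inj}.
\end{proof}

\subsection{Superposition of the letters and proof of Theorem \ref{code}}

Take $\cC$ from Lemma \ref{alphabet}, which gives (i). Put $T=KL$, so that $e^{\sigma_jT}\leq N^{1-\eta}$. For $0\leq l<K$ and $w\in\cC$, Lemma \ref{shadow} provides $\bar v_l(w)\in N^{-1}\Gamma$ with
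\[
|A^t\bar v_l(w)-A^{t-lL}w|\leq CN^{-\eta}\ ,\qquad0\leq t\leq T\ .
\]
We lift $\bar v_l(w)$ to $N^{-1}\Gamma_j$ and call $v_l(w)$ its image in $G_{N,j}$.

Let $u,u'\in\cC^K$ with $u_i\neq u_i'$. Choose $t\in[0,L]$ such that $[A^t(u_i-u_i')]\geq2\epsilon$. Since $iL+t\leq T$, we have in $V$
\[
A^{iL+t}\sum_{l\geq i}\big(\bar v_l(u_l)-\bar v_l(u_l')\big)=A^t(u_i-u_i')+\sum_{l>i}A^{t-(l-i)L}(u_l-u_l')+O(KN^{-\eta})\ .
\]
The exponents $t-(l-i)L$ are distinct and nonpositive. By \eqref{param}, the sum on the right has norm at most $\epsilon/2$. As $K=O(\log N)$, the last term is smaller than $\epsilon/2$ for large $N$. So the value of $[\,\cdot\,]$ on the left hand side exceeds $\epsilon$, which is (ii). \qed

\appendix

\section{An example of a singular semiclassical measure}\label{app}

Here we prove Theorem \ref{sing}. As in \cite{BoD,FND}, we use values of $N$ for which $A$ has a short period modulo $N$. The eigenstates are chosen differently: they maximize a sum of almost commuting observables.

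It is enough to find, for some fixed $\ell$, unit eigenvectors $\psi$ of $M_N^\ell$ whose Husimi measures converge to a singular measure $\mu$. Indeed, such a $\psi$ is the sum of $\ell$ orthogonal vectors $\ell^{-1}\sum_{t=0}^{\ell-1}\zeta^{-t}M_N^t\psi$, where $\zeta$ runs over the $\ell$-th roots of its eigenvalue. One of them is an eigenvector of $M_N$ with squared norm at least $1/\ell$. By the Cauchy--Schwarz inequality, its normalized Husimi measure is at most $\sum_{t<\ell}\mu_{M_N^t\psi}$. Every weak limit is then bounded by $\sum_{t<\ell}A^t_*\mu$, which is singular. In particular we may replace $A$ by $A^2$, and so assume that its eigenvalues are $e^{\pm\lambda}$ with $\lambda>0$.

We write $\|w\|$ for the distance from $w$ to $\Z^2$. We will use the following direct consequences of the definitions:
\begin{equation}\label{calc}
\|\Op(a)\Op(b)-\Op(ab)\|\leq\frac CN\|a\|_{C^5}\|b\|_{C^5}\ ,\qquad\|\Op(a)-\Op^+(a)\|\leq\frac CN\|a\|_{C^5}\ .
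\end{equation}

Let $B={}^tA$ and $s_t:=\sinh(t\lambda)/\sinh\lambda\in\Z$. Then $B^t=s_tB-s_{t-1}$ and $B^t-B^{-t}=s_t(B-B^{-1})$. We take $N=s_q$, so that $B^{2q}\equiv1$ modulo $N$. Fix a nonzero $k\in2(B-1)\Z^2$.

By \eqref{weyl} the scalars $W(2Nl)$, $l\in\Z^2$, form a character of $\Z^2$. By \eqref{egorov} this character is trivial on $(B-1)\Z^2$. Since $B^{2q}k-k\in2N(B-1)\Z^2$, the operators
\[
W_t:=W(B^tk)=M_N^{-t}W(k)M_N^t
\]
are $2q$-periodic in $t$. By \eqref{transl}, conjugation by $W_t$ translates symbols by $w_t:=JB^tk/N\in\T^2$. These points are also $2q$-periodic, and
\begin{equation}\label{homo}
Aw_t=w_{t-1}\ ,\qquad\|w_t\|\leq Ce^{-\lambda(q-|t|)}\quad\text{for }|t|\leq q\ .
\end{equation}
Here and below $C$ depends only on $A$ and $k$.

Let $\ell$ be a large even integer, and let $q\to\infty$ through the odd multiples of $\ell/2$. Put $I:=\ell\Z\cap(-q,q)$ and
\[
P:=\frac12\sum_{t\in I}(W_t+W_t^{-1})\ .
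\]
This selfadjoint operator commutes with $M_N^\ell$. Let $E$ be its largest eigenvalue, and let $\psi$ be a unit eigenvector of $M_N^\ell$ with $P\psi=E\psi$. Along a subsequence $\mu_\psi$ converges to an $A^\ell$-invariant measure $\mu$. The maximality of $E$ gives the following inequality.

\begin{lemma}\label{var}
Let $\ell$ be large enough and $F(z):=-2\cos(2\pi k\cdot z)-\frac1{10}$. For every real $a\in C^\infty(\T^2)$ one has, as $q\to\infty$,
\[
\int Fa^2\,d\mu_\psi\leq\sum_{t\in I}\sum_\pm\int|a(z\pm w_t)-a(z)|^2\,d\mu_\psi(z)+o(1)\ .
\]
\end{lemma}

\begin{proof}
Modulo $1$ we have $k\cdot w_{q+1}=\omega(k,Bk)s_{q+1}/s_q$. This tends to $\omega(k,Bk)e^\lambda$, which is irrational because $B$ has no rational eigenvector. Fix an integer $n$, depending only on $A$ and $k$, such that $n\,k\cdot w_{q+1}$ is within $1/100$ of $1/2$ modulo $1$ for all large $q$.

Let $R:=W_{q+1}^n$. Then $R^{-1}W_tR=e^{2\pi\im n\,k\cdot w_{q+1-t}}W_t$. For $t=0$ this phase is within $2\pi/100$ of $-1$. For the other $t\in I$ it is $1+O(e^{-\lambda|t|})$, by \eqref{homo}. So for $\ell$ large
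\[
R^{-1}PR-P\geq\Op(F)\ .
\]
Put $G:=\Op(a)$. Since $R^{-1}PR\leq E$ and $P\psi=E\psi$, we get
\begin{equation}\label{double}
\langle\Op(F)G\psi,G\psi\rangle\leq\langle(E-P)G\psi,G\psi\rangle=\tfrac12\big\langle[G,[G,P]]\psi,\psi\big\rangle\ .
\end{equation}
Let $D_t^\pm:=\Op(a(\cdot\pm w_t)-a)$. Then $[G,W_t]=W_tD_t^+=-D_t^-W_t$, and therefore
\[
[G,[G,W_t]]=-D_t^-W_tD_t^++W_t[G,D_t^+]\ .
\]
By \eqref{calc}, the expectation of this operator in $\psi$ has modulus at most $\|D_t^-\psi\|\,\|D_t^+\psi\|+O(\|w_t\|/N)$. The same bound holds for its adjoint $[G,[G,W_t^{-1}]]$. We insert these bounds in \eqref{double} and use \eqref{calc} to express both sides as integrals against $\mu_\psi$. The errors add up to $O(1/N)$, because $\sum_{t\in I}\|w_t\|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Lebesgue measure $dz$ is ergodic for $A^\ell$. Hence $\mu=\beta\,dz+\mu_s$, where $\beta\geq0$ is a constant and $\mu_s$ is singular and $A^\ell$-invariant. We show that $\beta=0$.

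Given $\eta>0$, choose a smooth function $0\leq f\leq1$ with $\int(1-f)\,dz+\int f\,d\mu_s\leq\eta$. By invariance, the average
\[
\phi:=\frac1L\sum_{i=0}^{L-1}f\circ A^{i\ell}
\]
satisfies the same inequality. So $\phi^2\mu-\beta\,dz$ has total variation at most $2\eta$. By \eqref{homo},
\[
b_t:=\|\phi(\cdot+w_t)-\phi\|_\infty\leq\frac{\|\nabla f\|_\infty}{L}\sum_{i=0}^{L-1}\|w_{t-i\ell}\|\ .
\]
The sum of $\|w_t\|$ over a period is at most $C$. Thus, when $L\ell\leq2q$, we have $b_t\leq C\|\nabla f\|_\infty/L$ and $\sum_{t\in I}b_t\leq C\|\nabla f\|_\infty$. Moreover $q-|t|\geq\ell/2$ on $I$, so $\sum_{t\in I}\|w_t\|^2\leq Ce^{-\lambda\ell}$.

Apply Lemma \ref{var} to $a=g\phi$, with $g(z):=1-\cos(2\pi k\cdot z)$. Since $|a(z\pm w_t)-a(z)|\leq C\|w_t\|\phi(z)+2b_t$, the limit $q\to\infty$ gives
\[
\int Fg^2\phi^2\,d\mu\leq Ce^{-\lambda\ell}\int\phi^2\,d\mu+\frac{C\|\nabla f\|_\infty^2}{L}\ .
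\]
Letting $L\to\infty$ and then $\eta\to0$, we obtain
\[
\beta\int Fg^2\,dz\leq Ce^{-\lambda\ell}\beta\ .
\]
Since $\int Fg^2\,dz=2-\frac3{20}$, this forces $\beta=0$ when $\ell$ is large.
\end{proof}

\end{document}
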